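# Canonical Descriptions of Finite Structures: Saving the Exponential in the Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *canonical form* of a finite structure is an isomorphic copy that depends only on its isomorphism type. We prove that a relational structure of size $m$ and treewidth $k$, in particular a graph, can be brought to a canonical form deterministically in time $2^{\operatorname{polylog}k}m^{O(1)}$. The best earlier bounds, even for isomorphism testing, were $2^{k\operatorname{polylog}k}m^{O(1)}$ and $m^{\operatorname{polylog}k}$. A polynomial dependence on $k$ would put graph isomorphism in P.

The proof rests on three results of independent interest. Every hereditarily finite object of size $m$ over an $n$-element set, with cosets of permutation groups allowed as entries, can be canonized in time $2^{\operatorname{polylog}n}m^{O(1)}$. Every proper subgroup of a permutation group $G$ of degree $n$ is intransitive in some transitive action of $G$ of degree $2^{\operatorname{polylog}n}$. Graphs of treewidth $k$ have isomorphism-invariant families of decompositions of width $k^{O(1)}$, computable in polynomial time.

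## 1 Introduction

Let $M$ be a finite relational structure. To identify $M$ is to give a description that fits $M$ and no other structure, up to isomorphism. Pikhurko and Verbitsky [PV] measure such a description by its quantifier rank. They name the elements of a *base* of $M$ and describe the other elements in terms of these names.

We ask how much time it takes to compute a description. The strongest version of this task is to find a *canonical form*, that is, a copy of $M$ depending only on the isomorphism type of $M$. Naming elements is again the basic method, but now it is expensive: there is no preferred way to name $k$ elements, and there are $k!$ ways in all.

The standard setting in which few names are needed at any one time is that of small treewidth. Let $M$ have size $m$ and let its Gaifman graph have treewidth $k$. For graphs, Bodlaender [Bo] tests isomorphism in time $m^{O(k)}$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [LPPS] find a canonical form in time $2^{O(k^5\log k)}m^{O(1)}$. The two best known isomorphism tests are incomparable. One takes time $2^{k\operatorname{polylog}k}m^{O(1)}$ [GNSW], and the other takes time $m^{\operatorname{polylog}k}$ [W]. Wiebking [W] asked for the natural common improvement. We obtain it, and for canonization: a canonical form is computable in time
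$$2^{\operatorname{polylog}k}\,m^{O(1)}\tag{1}$$
(Theorem 6.1). Thus polynomial time suffices up to treewidth $2^{(\log m)^\varepsilon}$ for some $\varepsilon>0$, while the earlier bounds are polynomial only for treewidth below $\log m$. Since $k<m$, improving the first factor of (1) below quasipolynomial would do the same for general graph isomorphism.

The main obstacle is that very many pieces of a graph may be attached to the same few vertices, each imposing its own group of symmetries on them. Merging the pieces is the *multiple-coset problem* of [GNSW]. It belongs to the framework of [SW], which treats arbitrary nested sets and tuples of elements and cosets over an $n$-element ground set. For such an object of size $m$, the known canonization times are $2^{O(n)}m^{O(1)}$ [SW] and $m^{\operatorname{polylog}n}$ [W]. We prove the bound
$$2^{\operatorname{polylog}n}\,m^{O(1)}\tag{2}$$
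(Theorem 5.1). It covers structures of any arity and of any higher type. It also shows that a given base of $n$ elements costs only a quasipolynomial factor rather than $n!$ (Corollary 5.3).

To prove (2), we show that a proper subgroup of a permutation group is always detected by an action of quasipolynomial degree (Theorem 5.2). This lets us index cosets by distinct subsets of a slightly larger ground set. Families indexed in this way are handled by a reduction from $m$ members to $m^{3/4}$ members. To pass from (2) to (1) we need invariant decompositions with small bags. The bags in [LPPS] have exponential size. We obtain polynomial size from the unique optimum of a convex program.

**Related work.** We use Babai's quasipolynomial canonization [B16, B19] as a black box, in the form given by Wiebking [W]. The faster isomorphism test announced in [HJ] is not needed. Wiebking proves (2) for relations. For hypergraphs, a special case of (2) asked about in [B18], the bound $m^{\operatorname{polylog}n}$ is due to him and to Neuen [N]. Quantifier rank was first applied to isomorphism testing for bounded treewidth in [GV].

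Our recursion over orbits and subsets follows Luks [L82, L99] and [SW]. The supports of Section 3 are related to those of [BGS] and [B16]. The rank argument of Section 3.3 goes back to the inequality of Ray-Chaudhuri and Wilson for designs [RW]. In Section 6, the preprocessing, the treatment of small boundaries and the uncrossing of cuts come from [LPPS], and the linear constraints are those of a spreading metric [ENRS]. The proof depends on the classification of finite simple groups through the results that we cite.

**Organization of the paper.** Section 2 collects definitions and known facts. Section 3 contains the group theory. Section 4 treats families indexed by subsets. The bounds (2) and (1) are proved in Sections 5 and 6, respectively. Section 7 lists some questions.

## 2 Background

### 2.1 Notation

In Sections 2–5, $V$ is a set of $n\ge2$ elements and $s=\max\{5,\lceil\log_2n\rceil\}$. We write $\mathrm{qp}$ for any quantity bounded by $2^{O(s^c)}$ with an absolute constant $c$. We set $[n]=\{1,\dots,n\}$.

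Groups act on the left and are given by generators. We use the standard polynomial-time algorithms for them [Se]. The pointwise stabilizer of a set $C$ in $G$ is $G_{(C)}$. The *trace* of a set $e$ on a set $W$ is $e\cap W$.

### 2.2 Basic definitions

A *labeling* is a bijection $\lambda:V\to[n]$. A *labeling coset* is a set $\Lambda=\lambda G$ with $G\le\operatorname{Sym}(V)$. We call $G$ the *group of* $\Lambda$.

*Objects* over $V$ are built from elements of $V$, labeling cosets and natural numbers by forming finite sets and tuples. The *size* of an object is $n$ plus the length of its encoding, with equal subobjects stored once. A bijection $\mu:V\to V'$ acts on objects; it fixes numbers and takes $\Lambda$ to $\Lambda\mu^{-1}$. Objects over $[n]$ have a linear order computable in polynomial time [SW].

A coset $\Lambda$ *pins* an object $\mathcal X$ if its group is contained in $\operatorname{Aut}(\mathcal X)$. Then $\lambda\mathcal X$ is the same for all $\lambda\in\Lambda$, and we denote it by $\Lambda\mathcal X$. A construction is *equivariant* if it commutes with bijections of the ground set. A *canonical labeling* is an equivariantly computed coset $\Lambda$ that pins the input $\mathcal X$. Its group then equals $\operatorname{Aut}(\mathcal X)$, and $\Lambda\mathcal X$ is a canonical form.

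All our constructions are equivariant. Whenever a choice is needed, it is made on the ordered set $[n]$, starting from generators that depend only on the group concerned. So we only have to check that the output pins the input.

**Theorem 2.1** ([W]). *A canonical labeling of an object of size $m$ is computable in time $m^{\operatorname{polylog}n}$.*

In particular, objects of size $\mathrm{qp}$, intersections of groups and set stabilizers take time $\mathrm{qp}$.

Suppose that $\Theta_i$ pins $\mathcal X_i$ for each $i$ in some index set. Let $r_i$ be the position of $\Theta_i\mathcal X_i$ among the distinct objects of this form. We call $\tau_i=(r_i,\Theta_i)$ the *tag* of $\mathcal X_i$. The next lemma is a version of object replacement [SW].

**Lemma 2.2.** *For any objects $y_i$, a coset that pins $\{(y_i,\tau_i)\}_i$ also pins $\{(y_i,\mathcal X_i)\}_i$.*

**Proof.** Let $g\tau_i=\tau_j$ and $\theta\in\Theta_i$. Then $\theta g^{-1}\in\Theta_j$ and $\theta\mathcal X_i=\theta g^{-1}\mathcal X_j$. Hence $g\mathcal X_i=\mathcal X_j$. ∎

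Thus, once some objects are pinned, Theorem 2.1 pins a set of $\mathrm{qp}$ many of them, and hence their union. By iterating pairs, it also pins a tuple of them of any length. The time is $\mathrm{qp}$ times a polynomial in their total size.

### 2.3 Facts about permutation groups

**(F1)** [DM, Theorem 5.2A] Let $|A|\ge10$ and $1\le r\le|A|/4$. A subgroup of $\operatorname{Alt}(A)$ of index less than $\binom{|A|}r$ contains $\operatorname{Alt}(A')$ for some $A'\subseteq A$ with $|A\setminus A'|<r$.

**(F2)** (The transitive case of the Unaffected Stabilizers Theorem [B16].) Suppose that a transitive group of degree $b$ maps onto $\operatorname{Alt}(d)$, where $d>\max\{8,2+\log_2b\}$. Then a point stabilizer does not map onto $\operatorname{Alt}(d)$.

**(F3)** [DM, §4.3 and §7.3] A primitive group has at most two minimal normal subgroups. They are transitive and isomorphic to each other. A finite 6-transitive group contains the alternating group.

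**Lemma 2.3.** *There is $Q=\mathrm{qp}$ with the following property. Given $G\le\operatorname{Sym}(V)$ and an orbit $W$ of $G$ with $|W|\ge2$, one can find in time $\mathrm{qp}$ a subgroup $G_0\trianglelefteq G$ of index at most $Q$ and one of the following outcomes.*

*(a) All orbits of $G_0$ in $W$ have size at most $|W|/2$.*

*(b) $G_0$ is transitive on $W$, and we have disjoint families $\Gamma_1,\dots,\Gamma_\ell$, each consisting of $d$ subsets of $W$, where $1\le\ell\le s$ and $10s^2\le d\le n$. The group $G$ permutes the families, and $G_0$ induces $\operatorname{Alt}(\Gamma_i)$ on each. The kernel of this action has orbits of size at most $|W|/2$ in $W$. No stabilizer in $G_0$ of a point of $W$ induces $\operatorname{Alt}(\Gamma_i)$.*

**Proof.** Take a system of $b\ge2$ blocks in $W$ on which $G$ is primitive. By Cameron's theorem, in the form of [Ma], there are two possibilities. Either the induced group has order $b^{O(\log b)}$, or it lies between $\operatorname{Alt}(d)^\ell$ and $\operatorname{Sym}(d)\wr\operatorname{Sym}(\ell)$ acting on $\ell$-tuples of $r$-subsets of $[d]$, where $1\le r\le d/2$ and $d^\ell\le b$. The latter structure can be found in polynomial time [BLS].

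If the second possibility holds with $d\ge10s^2$, let $G_0$ be the preimage of $\operatorname{Alt}(d)^\ell$. For each $a\in[d]$, put into $\Gamma_i$ the union of the blocks whose $i$th coordinate contains $a$. This gives (b). Otherwise the induced group has order $\mathrm{qp}$, and the kernel of the action on the blocks gives (a). ∎

If $G$ is the group of a coset $\Lambda$, we apply the lemma on $[n]$ and pull the result back along some $\lambda\in\Lambda$. The group $G_0$ and the set $\{\Gamma_1,\dots,\Gamma_\ell\}$ do not depend on $\lambda$.

## 3 Exploring groups with a large alternating quotient

In this section $G\le\operatorname{Sym}(V)$, and $\varphi:G\to\operatorname{Alt}(\Gamma)$ is an epimorphism with kernel $N$, where $d=|\Gamma|\ge10s^2$.

### 3.1 A few useful subgroups

For $A\subseteq\Gamma$ with $|A|\ge5$, let $G[A]=\varphi^{-1}(\operatorname{Alt}(A))$. If two normal subgroups of $G[A]$ map onto $\operatorname{Alt}(A)$, then so does their commutator, and hence their intersection. So there is a smallest such normal subgroup. We denote it by $L_A$, and we set $K_S=L_{\Gamma\setminus S}$.

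**Lemma 3.1.**

1. *$gL_Ag^{-1}=L_{gA}$. In particular, $L_A$ is normalized by $N$ and by every $L_B$ with $B\cap A=\emptyset$.*
2. *No proper normal subgroup of $L_A$ maps onto $\operatorname{Alt}(A)$. In particular, $L_A$ is perfect.*
3. *If $A\subseteq B$, then $L_A\le L_B$. If $A\cap B\ne\emptyset$, then $\langle L_A,L_B\rangle=L_{A\cup B}$. Hence $L_A$ is generated by the groups $L_B$ for the 5-subsets $B$ of $A$.*
4. *$L_A$ is computable in polynomial time.*

**Proof.** Item 1 is immediate. As above, $L_A$ has a smallest normal subgroup mapping onto $\operatorname{Alt}(A)$. By uniqueness it is normal in $G[A]$, which proves Item 2.

If $A\subseteq B$, then $L_B\cap G[A]$ is normal in $G[A]$ and maps onto $\operatorname{Alt}(A)$, so it contains $L_A$. If $A$ meets $B$, then $\langle L_A,L_B\rangle$ maps onto $\operatorname{Alt}(A\cup B)$ and is normalized by $N$. It is therefore normal in $G[A\cup B]$. Item 3 follows.

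For Item 4, start with $R=G[A]$. Compute the derived subgroup of $R$ and the centralizers in $R$ of the factors of a chief series [Ró, KL]. If one of these is proper and maps onto $\operatorname{Alt}(A)$, replace $R$ by it and repeat. A normal subgroup $U$ of $R$ mapping onto $\operatorname{Alt}(A)$ contains $L_A$, by Item 2 applied to $[U,L_A]$. So $L_A\le R$ throughout. At the end $R$ is perfect, so each maximal normal subgroup of $R$ is one of the centralizers. None of them maps onto $\operatorname{Alt}(A)$, and hence $R=L_A$. ∎

**Lemma 3.2.** *Let $r\ge3$ and $|A|\ge4r$. Suppose that a point $y$ has an orbit of size at most $2^r$ in some action of $L_A$. Then $L_{A'}$ fixes $y$ for some $A'\subseteq A$ with $|A\setminus A'|<r$.*

**Proof.** By (F1), the image of the stabilizer of $y$ contains $\operatorname{Alt}(A')$ with $|A\setminus A'|<r$. Let $R=L_A\cap G[A']$, and let $R_0$ be the kernel of $R$ on the orbit $Ry$. The stabilizer $R_y$ maps onto $\operatorname{Alt}(A')$, and $|A'|>3r$. By (F2), $\varphi$ does not factor through $R/R_0$. So $R_0$ maps onto the simple group $\operatorname{Alt}(A')$. By Lemma 3.1(2), $L_{A'}=[R_0,L_{A'}]\le R_0$. ∎

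In particular, each $v\in V$ is fixed by $K_S$ for some $S$ with $|S|<s$. By Lemma 3.1(3) there is a least such $S$. We call it the *support* of $v$ and denote it by $\sigma(v)$. Supports are computable in time $\mathrm{qp}$, and $\sigma(gv)=g\sigma(v)$.

### 3.2 Differences

A *$j$-difference* is an element $D=(1-g_j)\cdots(1-g_1)$ of the group ring, where $g_i\in L_{B_i}$ and $B_1,\dots,B_j$ are disjoint 5-subsets of $\Gamma$.

**Lemma 3.3.** *Let $E$ be a $G$-module over any field with $\dim E<q^j$. If $u\in E$ is fixed by $L_A$ and $|A|\ge5jq$, then $Du=0$ for every $j$-difference $D$.*

**Proof.** Suppose that $Du\ne0$. Choose pairwise disjoint 5-sets $B_{i,c}$, for $i\in[j]$ and $c\in[q]$, with $B_{i,1}=B_i$ and all the others inside $A$. For $\bar c\in[q]^j$, choose $h_{\bar c}\in G$ that preserves the union of these sets and takes each $B_i$ to $B_{i,c_i}$. Put $u_{\bar c}=h_{\bar c}u$ and $D_{\bar c}=h_{\bar c}Dh_{\bar c}^{-1}$. Then $D_{\bar c}u_{\bar c}\ne0$.

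Let $\bar b\ne\bar c$, say $b_i\ne c_i$. The set $B=B_{i,b_i}$ lies in $h_{\bar c}A$, so $L_B$ fixes $u_{\bar c}$. The first $i-1$ factors of $D_{\bar b}$ preserve the fixed space of $L_B$, by Lemma 3.1(1). The $i$th factor annihilates this space. Thus $D_{\bar b}u_{\bar c}=0$. It follows that the $q^j$ vectors $u_{\bar c}$ are linearly independent, a contradiction. ∎

**Remark 3.4.** Suppose that $u\ne0$ is annihilated by all $j$-differences, and let $T\subseteq\Gamma$ with $|T|\ge5j$. Take a longest difference $D$, possibly empty, with $Du\ne0$ and all $B_i\subseteq T$. Its length is less than $j$. By Lemma 3.1(3), $Du$ is fixed by $L_{T\setminus\bigcup B_i}$.

### 3.3 Set systems with a symmetric deck

Let $W\subseteq V$ be $G$-invariant. For $T\subseteq\Gamma$, put $W_T=\{v\in W:\sigma(v)\subseteq T\}$. The *$t$-deck* of a family $F\subseteq2^W$ is the set of triples $(T,p,c)$ such that $|T|=t$ and exactly $c>0$ members of $F$ have trace $p$ on $W_T$.

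**Proposition 3.5.** *Let $j\ge s$, $q=\lfloor d/(10j)\rfloor\ge3$ and $|F|<q^j$. If the $30j$-deck of $F$ is $G$-invariant, then each $e\in F$ is fixed by $K_S$ for some $S$ with $|S|=6j$.*

**Proof.** Let $X=\{ge:g\in G,\ e\in F\}$. Let $f_{T,p}:X\to\mathbb R$ be the indicator of having trace $p$ on $W_T$. The functions $f_{T,p}$ with $|T|=15j$ span a $G$-module $E$, in which $gf_{T,p}=f_{gT,gp}$.

*Claim A.* $\dim E\le|F|$.

*Proof of Claim.* If $f\in E$, then $f^2$ is a linear combination of functions $f_{T,p}$ with $|T|=30j$. As the deck is invariant, $\sum_{e\in F}f(ge)^2$ does not depend on $g\in G$. So if $f$ vanishes on $F$, it vanishes on $X$. □

Now fix $e\in F$.

*Claim B.* Each $T$ of size $15j$ has a subset $A$ with $|T\setminus A|\le6j$ such that $L_A$ fixes $p=e\cap W_T$.

*Proof of Claim.* The function $f_{T,p}$ is nonzero and fixed by $K_T$, and $|\Gamma\setminus T|\ge d/2\ge5jq$. So Lemma 3.3 and Remark 3.4 apply. They give a difference $D$ of length less than $j$ such that $Df_{T,p}$ is nonzero and fixed by $L_{A_0}$, where $A_0=T\setminus\bigcup B_i$.

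The nonzero functions $f_{T,p'}$ are linearly independent and are permuted by $L_T$. At most $2^j$ of them occur in $Df_{T,p}$. Hence some $gp$, with $g$ a product of some of the $g_i$, has an $L_{A_0}$-orbit of size at most $2^j$. Since $g$ normalizes $L_{A_0}$, so does $p$. Apply Lemma 3.2 with $r=j$. □

Any two sets $A$ as in Claim B intersect, so there is a largest one, $A_T$. Choose $T$ so that $S=T\setminus A_T$ has maximum size. Fix $Z\subseteq A_T$ with $|Z|=7j$, and put $U=S\cup Z$.

*Claim C.* If $T'\supseteq U$ and $|T'|=15j$, then $A_{T'}=T'\setminus S$.

*Proof of Claim.* By the choice of $T$, it suffices to show that $S\cap A_{T'}=\emptyset$. Suppose that $a\in S\cap A_{T'}$. Since $|Z\cap A_{T'}|\ge j$, we can form a 5-set $B$ from $a$ and four points of $Z\cap A_{T'}$. The group $L_B$ fixes $e\cap W_{T'}$ and $U$, and hence it fixes $e\cap W_U$.

Each $h\in L_{A_T\setminus B}$ fixes $e\cap W_T$ and normalizes $L_B$. So $L_B$ also fixes $h(e\cap W_U)=e\cap W_{hU}$. As $|Z\setminus B|\ge s$, the sets $W_{hU}$ cover $W_T$. Thus $L_B$ fixes $e\cap W_T$. Then so does $L_{A_T\cup B}$, contrary to the maximality of $A_T$. □

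Let $B$ be any 5-subset of $\Gamma\setminus S$. By Claim C, $L_B$ fixes $e\cap W_{T'}$ for all $T'\supseteq U\cup B$ of size $15j$. These sets $W_{T'}$ cover $W$, because $|U\cup B|+s\le15j$. So $L_B$ fixes $e$, and therefore $K_S$ does. Finally, enlarge $S$ to size $6j$. ∎

### 3.4 The groups $K_S$ are intransitive in every action

The next statement makes no assumption on the size of $X$.

**Proposition 3.6.** *If $|S|=5s$ and $G$ acts on a set $X$ with $|X|>1$, then $K_S$ is intransitive on $X$.*

**Proof.** Suppose not. Every $K_{S'}$ with $|S'|\le5s$ contains a conjugate of $K_S$, so
$$K_{S'}\text{ is transitive on }X\text{ whenever }|S'|\le5s.\tag{3}$$
Passing to a quotient, we may assume that $G$ is primitive on $X$. For a point stabilizer $H$ we have $G=HK_S$. So $\varphi(H)$ is $5s$-transitive, and it equals $\operatorname{Alt}(\Gamma)$ by (F3). Thus $N$ is transitive on $X$. Let $U$ be a minimal normal subgroup of the group induced by $G$ on $X$, chosen inside the image of $N$.

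*Case 1: $U$ is abelian.* Then $U$ is a vector space over some $\mathbb F_p$, and $G$ acts on $X$ as on an affine space over $U$. Since $|U|$ divides $n!$, we have $\dim U<n\le2^s$.

Take disjoint sets $A_1,\dots,A_s\subseteq\Gamma$ of size $10s$. Each support $\sigma(v)$ misses one of them, so $\bigcap_iL_{A_i}=1$. By Lemma 3.1(1),
$$[N,L_{A_1},\dots,L_{A_s}]\le\bigcap\nolimits_iL_{A_i}=1.$$
Hence $[U,L_{A_i}]\ne U$ for some $i$. In other words, $L_{A_i}$ fixes a nonzero vector of the dual module $U^*$.

Apply Lemma 3.3 with $q=2$ and $j=s$, and then Remark 3.4 with $T=\Gamma$. We obtain a nonzero vector of $U^*$ fixed by some $K_{S'}$ with $|S'|<5s$. So $U'=[U,K_{S'}]\ne U$. The $U'$-orbits in $X$ form an affine space over $U/U'$, on which $K_{S'}$ acts by translations. Being perfect, it acts trivially there. This contradicts (3).

*Case 2: $U$ is nonabelian.* Let $Y$ be a primitive quotient of the $N$-set $X$ with $|Y|>1$, and let $\bar N$ be the group induced on $Y$. As $U$ is transitive, its image in $\bar N$ is a nontrivial normal subgroup and a direct product of nonabelian simple groups. By (F3), $\bar N$ has one or two minimal normal subgroups $U_i$, and they are perfect.

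For each $i$ there is an $N$-orbit $O_i\subseteq V$ such that the image of $N_{(O_i)}$ does not contain $U_i$. Otherwise $U_i$ would lie in the image of the iterated commutator of the groups $N_{(O)}$ over all orbits $O$, and that commutator is trivial.

Points in one $N$-orbit have the same support. So some $K_{S'}$ with $|S'|<2s$ fixes all the $O_i$ pointwise. The image of $P=K_{S'}\cap N$ is normal in $\bar N$ and contains no $U_i$, so it is trivial. Therefore $P$ has more than one orbit on $X$.

Both $N$ and $K_{S'}$ act transitively on the set of $P$-orbits. These actions commute, because $[N,K_{S'}]\le P$. So the simple group $K_{S'}/P\cong\operatorname{Alt}(\Gamma\setminus S')$ acts regularly on this set. For $a\notin S'$, the image of $K_{S'\cup\{a\}}$ in it is proper and hence intransitive. This again contradicts (3). ∎

## 4 Canonizing families indexed by subsets

A *tagged hypergraph* is a set $F$ of pairs $(e,\tau_e)$, where the *edges* $e\subseteq V$ are distinct and each $\tau_e$ consists of a number and a labeling coset. Numbers may be replaced by their ranks, so we ignore their length. For $W'\subseteq V$, a *fiber over $W'$* consists of all tagged edges with one given trace on $W'$.

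**Proposition 4.1.** *A canonical labeling of a tagged hypergraph with at most $m$ edges is computable in time $\mathrm{qp}\cdot m^{O(1)}$.*

We fix $m\ge n^s$ and assume an *oracle* that canonically labels tagged hypergraphs with at most $m^{3/4}$ edges. The oracle is eliminated in Section 4.2.

### 4.1 The procedure

The procedure $\operatorname{Pin}(W,F)$ receives a *window* $W\subseteq V$ and a tagged hypergraph $F$ with at most $m$ edges, all contained in $W$. It returns a coset that pins $F$.

It maintains a coset $\Lambda$ whose group $G$ preserves $W$. Initially $\Lambda$ consists of all labelings that list $W$ first. Each round either shrinks $G$, or pins and removes a part of $F$, or pins all that remains and stops. After the last round we pin the tuple of all these parts, and thereby the original $F$. A round follows the first applicable case.

*Case 1: $|F|\le m^{3/4}$.* Call the oracle and stop. This includes the case $|W|\le1$.

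*Case 2: $G$ is intransitive on $W$, or Lemma 2.3 gives outcome (a).* In the first situation put $G_0=G$. Split $\Lambda$ into at most $Q$ cosets with group $G_0$. Each of them orders the orbits $W_1,\dots,W_b$ of $G_0$ in $W$ by their least labels. For each coset we do the following.

For $i=b,\dots,0$ we pin all fibers over $W_1\cup\dots\cup W_i$. For $i=b$ these are single tagged edges. A fiber at level $i-1$ is a union of fibers at level $i$, whose traces on $W_i$ are distinct. Give each of these traces the tag of its fiber, and call $\operatorname{Pin}$ with window $W_i$. By Lemma 2.2 the result pins the larger fiber. For each $i$ these calls have at most $|F|$ edges in total.

At level $0$ we have pinned $F$. Combine the at most $Q$ results by Lemma 2.2 and Theorem 2.1, and stop.

In the remaining cases Lemma 2.3 gives outcome (b). We apply Section 3 to the action of $G_0$ on each $\Gamma_i$. An *$h$-set* is an $h$-element subset of some $\Gamma_i$. Let $j$ be the least positive integer such that
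$$j\le d/200\quad\text{and}\quad\lfloor d/(10j)\rfloor^j>m,$$
and put $t=30j$. Since $m\ge n^s$, we have $j>s$. If there is no such $j$, put $t=d$.

*Claim A.* There are $m^{O(1)}$ $h$-sets with $h\le t$.

*Proof of Claim.* If $j$ does not exist, then $20^{\lfloor d/200\rfloor}\le m$. As $d\ge250$, this gives $2^d\le m^{100}$. Otherwise $q=\lfloor d/(10(j-1))\rfloor\ge20$ satisfies $q^{j-1}\le m$ and $d/j\le q^2$. So each $\Gamma_i$ has at most $(3d/t)^t\le q^{60j}\le m^{120}$ subsets of size at most $t$. □

*Claim B.* Let $1\le h\le t$. Suppose that an object $\mathcal X_T$ of size $m^{O(1)}$ has been pinned for every $h$-set $T$. Then $\{(T,\mathcal X_T)\}_T$ can be pinned in time $\mathrm{qp}\cdot m^{O(1)}$.

*Proof of Claim.* For $U\subseteq\Gamma_i$ with $|U|\le h$, let $\mathcal Y_U=\{(T,\mathcal X_T):T\supseteq U\}$. If $|U|<h$, then $\mathcal Y_U$ is the union of at most $sn$ sets $\mathcal Y_{U\cup\{a\}}$. Pin these objects in order of decreasing $|U|$. □

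Let $\pi(h)$ be the maximum number of traces of $F$ on $W_T$ over all $h$-sets $T$.

*Case 3: $\pi(t)>m^{1/2}$.* If $\pi(2s)>m^{1/2}$, put $h=2s$. Otherwise let $h$ be the largest number with $2s\le h<t$ and $\pi(h)\le m^{1/2}$.

In both situations $\pi(h)>m^{1/4}$. For the second we use the product theorem [CGFS]: if every point lies in at least $r$ of the sets $U_1,\dots,U_b$, then the $r$th power of the size of a set family is at most the product of its numbers of traces on the $U_i$. For an $(h+1)$-set $T$, each point of $W_T$ lies in at least half of the sets $W_{T\setminus\{a\}}$ with $a\in T$. Hence $m^{1/2}<\pi(h+1)\le\pi(h)^2$.

Call a fiber *light* if it has at most $m^{3/4}$ edges. For an $h$-set $T$, let $F_T$ be the union of the light fibers over $W_T$. Since $\pi(h)>m^{1/4}$, some $F_T$ is nonempty.

Pin the light fibers by the oracle. For each $T$, their traces and tags form a tagged hypergraph on $W_T$, and pinning it pins $F_T$. If $\pi(h)\le m^{1/2}$, do this by the oracle. Otherwise $h=2s$, and we call $\operatorname{Pin}$ with window $W_T$.

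This window has size at most $|W|/2$. Indeed, take $v\in W$. By Lemma 2.3(b) there is some $a\in\sigma(v)$. For a random $g\in G_0$ the point $gv$ is uniform in $W$, and
$$\Pr[gv\in W_T]\le\Pr[ga\in T]=2s/d.$$

By Claim B we now pin $\bigcup_TF_T$. Remove it from $F$ and start a new round.

*Case 4: $\pi(t)\le m^{1/2}$.* Since $\pi(d)=|F|>m^{3/4}$, we have $t=30j$. Let $\mathcal D$ be the union of the $t$-decks of the edge set with respect to all the $\Gamma_i$.

*Subcase 4.1: $\mathcal D$ is not $G$-invariant.* For each $t$-set $T$, the traces on $W_T$ with their multiplicities form a tagged hypergraph; as the coset in each tag we take the set of all labelings. Pin it by the oracle. Claim B gives a coset $\Theta$ that pins $\mathcal D$. Replace $\Lambda$ by the canonical labeling of the pair $(\Lambda,\Theta)$. The new group is the intersection of $G$ with the group of $\Theta$, a proper subgroup of $G$. Start a new round.

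*Subcase 4.2: $\mathcal D$ is $G$-invariant.* For a $6j$-set $S$, let $F^S$ consist of the pairs $(e,\tau_e)$ in which $e$ is fixed by $K_S$. By Proposition 3.5 these sets cover $F$.

Take a $t$-set $T\supseteq S$. Every point of $W$ is moved into $W_T$ by some element of $K_S$. So an edge of $F^S$ is determined by its trace on $W_T$, and $|F^S|\le m^{1/2}$. Pin each $F^S$ by the oracle, pin $F$ by Claim B, and stop.

### 4.2 Estimation of the running time

A call has at most $m+n^2+1$ rounds. Apart from recursive calls, it uses $\mathrm{qp}\cdot m^{O(1)}$ steps and oracle queries. Calls with no edges are omitted.

Consider the calls made directly by $\operatorname{Pin}(W,F)$. Windows larger than $|W|/2$ occur only in Case 2 with $G$ intransitive, and for only one orbit. These calls have at most $|F|$ edges in total. The other calls have at most $Q'|F|$ edges in total, where $Q'=nQ+sn^{2s}$. Here the calls in Case 3 are charged to the edges removed in that round.

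Let $f(w)$ be the least number such that, whenever $|W|\le w$, the calls in the whole recursion tree have at most $f(w)|F|$ edges in total. Then $f(1)=1$ and
$$f(w)\le1+f(w-1)+Q'f(\lfloor w/2\rfloor).$$
So $f(w)\le2nQ'f(\lfloor w/2\rfloor)$, and $f(n)=\mathrm{qp}$. Thus there are at most $\mathrm{qp}\cdot m$ calls.

Now implement the oracle by the same algorithm with $\lfloor m^{3/4}\rfloor$ in place of $m$. The running time satisfies
$$\operatorname{Time}(m)\le R\,m^c\operatorname{Time}(\lfloor m^{3/4}\rfloor),$$
where $R=\mathrm{qp}$ and $c$ is an absolute constant. For $m\le m_0=\max\{R,n^s\}$ we use Theorem 2.1 instead, which takes time $\mathrm{qp}$. Above $m_0$ the factor $Rm^c$ is at most $m^{c+1}$. The exponents form a geometric series, so $\operatorname{Time}(m)\le\mathrm{qp}\cdot m^{4(c+1)}$. Proposition 4.1 is proved.

## 5 Canonizing arbitrary objects

**Theorem 5.1.** *A canonical labeling of an object of size $m$ over an $n$-element set is computable deterministically in time $2^{\operatorname{polylog}n}m^{O(1)}$.*

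Proposition 4.1 needs distinct subsets as indices, and a set of cosets comes with none. The next theorem supplies them.

### 5.1 Detecting a proper subgroup

**Theorem 5.2.** *Given a proper subgroup $H$ of $G\le\operatorname{Sym}(V)$, one can find in time $\mathrm{qp}$ a subgroup $B\le G$ of index $\mathrm{qp}$ such that $BH\ne G$.*

**Proof.** Let $Q_1=Qn^{5s}$. We prove the following statement by induction on $i$.

> Let $G$ act on $X$, where $|X|>1$. Let $C\subseteq D\subseteq V$ be $G$-invariant sets such that $G_{(C)}$ is transitive on $X$ and $G_{(D)}$ acts trivially on $X$. If all $G$-orbits in $D\setminus C$ have size at most $2^i$, then we can find a subgroup of index at most $Q_1^{i+1}$ that is intransitive on $X$.

The theorem is the case $X=G/H$, $C=\emptyset$, $D=V$ and $i=s$.

Suppose that an invariant set $C'$ lies strictly between $C$ and $D$. If $G_{(C')}$ is transitive on $X$, replace $C$ by $C'$. Otherwise replace $D$ by $C'$, and $X$ by the set of $G_{(C')}$-orbits. We may therefore assume that $W=D\setminus C$ is one orbit. As $G_{(C)}\ne G_{(D)}$, we have $|W|\ge2$ and $i\ge1$.

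Apply Lemma 2.3. In outcome (a), put $G_1=G_0$. In outcome (b), use the notation of Section 3 for the action of $G_0$ on $\Gamma=\Gamma_1$. Fix $S\subseteq\Gamma$ of size $5s$, and put $G_1=G_0[\Gamma\setminus S]=NK_S$. In both outcomes $|G:G_1|\le Q_1$.

The group $P=G_1\cap G_{(C)}$ is normal in $G_1$. It has index at most $Q_1$ in $G_{(C)}$, so it has at most $Q_1$ orbits on $X$. If it has more than one, the stabilizer in $G_1$ of one of them is intransitive and has index at most $Q_1^2$ in $G$. So assume that $P$ is transitive.

*Outcome (a).* Apply the induction hypothesis to $G_1$ and $X$.

*Outcome (b).* The group $G_1$ acts on the set $X'$ of $K_S$-orbits, and $|X'|>1$ by Proposition 3.6. As $P\trianglelefteq G_1$, either $P\le N$ or $P$ maps onto $\operatorname{Alt}(\Gamma\setminus S)$. In the latter case $P\ge K_S$ and $P=(P\cap N)K_S$. Either way $N_{(C)}=P\cap N$ is transitive on $X'$.

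The orbits of $N$ in $W$ have size at most $2^{i-1}$. By induction we find $B'\le N$ of index at most $Q_1^i$ that is intransitive on $X'$. Then $B'K_S$ is intransitive on $X$ and has index at most $Q_1^i$ in $G_1$. This completes the induction.

In the algorithm, a transitive action is stored as a point stabilizer $H$. A subgroup $P$ is transitive exactly when $|P||H|=|G||P\cap H|$. The stabilizer in $G_1$ of the orbit of the base point under a normal subgroup $P$ of $G_1$ is $P(H\cap G_1)$. So all steps reduce to Lemmas 2.3 and 3.1(4) and to intersections of groups. They take time $\mathrm{qp}$. ∎

### 5.2 Putting it together

We now prove Theorem 5.1. Process the subobjects of the input from the bottom up. Tuples are handled as in Section 2.2. In a set, replace the members by their tags and sort the tags by their numbers. This leaves a tuple of sets of labeling cosets. So it suffices to pin a set $J$ of at most $m$ labeling cosets.

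Each labeling coset has the form $H\lambda$ for a unique $H\le\operatorname{Sym}([n])$. Sorting once more, we may assume that $H$ is the same for all members of $J$. We construct a chain
$$\operatorname{Sym}([n])=H_0>H_1>\dots>H_r=H.$$
If $H_i\ne H$, Theorem 5.2 gives $B_i\le H_i$ of index $\mathrm{qp}$ with $B_iH\ne H_i$. Put
$$H_{i+1}=\{h\in H_i:B_iHh=B_iH\}.$$
This is a set stabilizer in an action of degree $\mathrm{qp}$, so it is computable in time $\mathrm{qp}$. We have $H\le H_{i+1}$ and $B_iH_{i+1}=B_iH$. Hence $H_{i+1}\ne H_i$, and $r\le n^2$.

Let $J_i=\{H_i\Lambda:\Lambda\in J\}$. For $\Delta\in J_i$, let $J(\Delta)$ be the set of members of $J$ contained in $\Delta$. We pin all the sets $J(\Delta)$ for $i=r,\dots,0$. For $i=r$ the coset $\Delta$ itself does this. For $i=0$ we obtain the required coset for $J$.

Let $\Delta\in J_i$ with $i<r$. The set $\Omega=\{B_i\lambda:\lambda\in\Delta\}$ has size $\mathrm{qp}$. To each $\Delta'\in J_{i+1}$ contained in $\Delta$, assign the edge
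$$e(\Delta')=\{B_i\lambda:\lambda\in\Delta'\}\subseteq\Omega.$$
These edges are distinct. Indeed, the union of the members of $e(H_{i+1}\lambda)$ is $B_iH\lambda$. For $\lambda,\lambda'\in\Delta$, the equality $B_iH\lambda=B_iH\lambda'$ implies $\lambda'\lambda^{-1}\in H_{i+1}$.

Give $e(\Delta')$ the tag of $J(\Delta')$. Extend the coset in this tag to the ground set $V\sqcup\Omega$ by listing $\Omega$ after $V$ in all possible ways. Proposition 4.1 pins the resulting tagged hypergraph. This takes time $\mathrm{qp}\cdot m^{O(1)}$, since quasipolynomial bounds are closed under composition.

The group of the output preserves $V$, because all tags list $V$ first. Restrict the output to $V$, keeping the relative order of the labels. The restriction pins the set of tags, and hence $J(\Delta)$ by Lemma 2.2. The step is equivariant because $\Omega$ and the edges are defined equivariantly from $\Delta$ and $J$. There are at most $n^2m$ such steps. Theorem 5.1 is proved.

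### 5.3 The case of a given base

Following [PV], call a set $B$ of elements of $M$ a *base* if the transposition of any two elements outside $B$ with the same quantifier-free type over $B$ is an automorphism of $M$.

**Corollary 5.3.** *If $M$ has size $m$ and $B$ is a base of $M$, then a canonical form of the pair $(M,B)$ is computable in time $2^{\operatorname{polylog}|B|}m^{O(1)}$.*

**Proof.** The type of an element outside $B$ is an object over $B$. In every tuple of every relation, replace the elements outside $B$ by their types, and record which entries are equal. Record also the number of elements of each type. Elements of one type can be permuted arbitrarily, so $M$ can be rebuilt from the resulting object, up to an isomorphism fixing $B$ pointwise. Apply Theorem 5.1 to this object. ∎

## 6 Canonizing structures of small treewidth

**Theorem 6.1.** *A canonical form of a relational structure $M$ of size $m$, whose Gaifman graph has treewidth $k$, is computable deterministically in time $2^{\operatorname{polylog}k}m^{O(1)}$.*

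The vocabulary may be part of the input. For now we assume that an upper bound $k\ge1$ on the treewidth is known, and we put $\kappa=k+1$.

### 6.1 Regions and moves

Start with the Gaifman graph. Join simultaneously all nonadjacent pairs that cannot be separated by at most $k$ other vertices, and repeat until nothing changes. Such a pair shares a bag in every tree decomposition of width at most $k$. So the resulting graph $I$ still has treewidth at most $k$.

A *region* is a nonempty connected vertex set $Z$ of $I$. Its *boundary* $\partial Z$ is the set of its neighbors outside $Z$. A *move* in $Z$ is a nonempty set $X\subseteq Z$. The *children* of the move are the components of $I[Z\setminus X]$. Their boundaries lie in $\partial Z\cup X$.

**Proposition 6.2.** *One can compute equivariantly, in time $m^{O(1)}$, a family of regions and a nonempty set of moves in each, with the following properties. The family contains the components of $I$ and all children of the chosen moves. For every chosen move $X$ in $Z$, we have $|\partial Z\cup X|=O(k^6)$.*

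The proof occupies Sections 6.1–6.3.

A *prime set* is a maximal vertex set inducing a connected subgraph with no clique separator. By [Le], there are at most $m$ prime sets, and they are computable in polynomial time. They are the bags of a tree decomposition in which adjacent bags intersect in cliques. Consequently, if $A$ is prime, every component of $I-A$ has a clique as its boundary. It follows that
$$\text{an induced path with both ends in a prime set }A\text{ stays in }A.\tag{4}$$

Let $Z$ be a region. Put $S=\partial Z$, $J=I[S\cup Z]$ and $\tau=2000\kappa^2$. We choose the moves in $Z$ as follows.

*Case 1: $S$ is a clique.* Consider all prime sets $A$ with $S\subsetneq A\subseteq S\cup Z$. If $A$ is a clique, choose the move $A\setminus S$. Otherwise choose the moves $\{x,y\}\setminus S$ for all nonadjacent $x,y\in A$.

At least one such $A$ exists. By the Helly property for subtrees, some prime set contains $S$ and meets $Z$. It has no vertex outside $S\cup Z$, since otherwise the clique $S$ would separate it.

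*Case 2: $S$ is not a clique and $|S|\le\tau$.* For each ordered pair of nonadjacent $x,y\in S$, take the minimum $x$–$y$ separator in $J$ that is closest to $x$. It is unique, is found by a flow computation, and has at most $k$ vertices. It meets $Z$, since some $x$–$y$ path has its interior in $Z$. The only move is the union of these separators, intersected with $Z$. Here $|S\cup X|\le\tau+k\tau^2$.

*Case 3: $S$ is not a clique and $|S|>\tau$.* The only move is the one given by Lemma 6.3 below.

### 6.2 Shrinking a large boundary

**Lemma 6.3.** *If $|S|>\tau$, one can compute equivariantly, in polynomial time, a move $X$ with $|X|\le32\kappa+8\kappa|S|$ such that all its children have boundaries smaller than $|S|$. Each vertex of $X$ lies on an induced path between two vertices of $S$.*

**Proof.** Give the vertices of $J$ weights $x_v\ge0$. The weight of a path includes its ends. Let $d_x(u,v)$ be the minimum of $1$ and the least weight of a $u$–$v$ path. Consider the constraints
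$$\sum_vx_v\le\kappa,\qquad\sum_{v\in S}d_x(u,v)\ge|S|/2\quad\text{for all }u\in S.\tag{5}$$
They are feasible. Indeed, $J$ has a set of at most $\kappa$ vertices whose removal leaves at most $|S|/2$ vertices of $S$ in each component, and its indicator satisfies (5).

With auxiliary variables for the distances, (5) is a linear system of polynomial size. Let $x$ be the solution minimizing $\sum_vx_v^2$. It is computable exactly in polynomial time [KTK]. It is unique, and therefore equivariant.

Let $X_0=\{v:x_v>1/32\}$, so that $|X_0|\le32\kappa$. Let $J'=J-X_0$ and $S'=S\setminus X_0$. Let $\operatorname{dist}(u,v)$ be the least weight of a $u$–$v$ path in $J'$, possibly infinite. For $u\in S'$ put
$$L_u=\{v\in S':\operatorname{dist}(u,v)\le1/8\},\qquad R_u=\{v\in S':\operatorname{dist}(u,v)>1/4\}.$$
Among the smallest vertex sets meeting all $L_u$–$R_u$ paths of $J'$, let $C_u$ be the one closest to $L_u$. Define
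$$X=Z\cap\Bigl(X_0\cup\bigcup_{u\in S'}C_u\Bigr).$$

Every $L_u$–$R_u$ path has weight more than $1/8$. By Menger's theorem $|C_u|<8\kappa$, which gives the bound on $|X|$.

By minimality, each vertex of $C_u$ lies on an induced $L_u$–$R_u$ path. Lightest paths can also be taken induced. So a vertex of $Z$ on no induced path between vertices of $S$ has weight $0$ at the optimum. This proves the last assertion of the lemma.

Let $Z'$ be a component of $I[Z\setminus X]$. It remains to prove that $|\partial Z'|<|S|$; this also shows that $X\ne\emptyset$. Let $Y_0$ be the component of $J'$ containing $Z'$. For $u\in S'$, let $Y_u$ be the component of $J'-C_u$ containing $Z'$. Write $\partial'$ for the boundary in $J'$, and set
$$g(U)=|\partial'U|+|U\cap S|=|U\cup\partial'U|-|U\setminus S|.$$
This function is submodular on the vertex sets of $J'$.

*Claim A.* If $Y$ is $Y_0$ or one of the $Y_u$, then $g(U\cap Y)\le g(U)$ for every $U$.

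*Proof of Claim.* By submodularity it suffices to show that $g(U)\ge g(Y)$ whenever $U\supseteq Y$. For $Y_0$ this is clear.

The set $Y_u$ misses $L_u$ or $R_u$. Say it misses $L_u$; the other case is the same. There are $|C_u|$ disjoint $L_u$–$R_u$ paths, each containing exactly one vertex of $C_u$. For each $c\in\partial'Y_u\subseteq C_u$, follow its path from $c$ back to $L_u$. This segment avoids $Y_u$. It starts in $U\cup\partial'U$ and ends in $S$, so it contains a vertex of $\partial'U\cup(U\cap S)$. These vertices, together with $Y_u\cap S$, show that $g(U)\ge g(Y_u)$. □

*Claim B.* One of the sets $Y_0$, $Y_u$ has $g$-value less than $|S|-32\kappa$.

*Proof of Claim.* If $|Y_0\cap S|\le2|S|/3$, take $Y_0$. Assume otherwise.

By (5), at most $2|S|/3$ vertices of $S'$ are within distance $1/4$ of any $u\in S'$. Hence $|R_u|\ge|S|/3-32\kappa>40\kappa$. Moreover, for each $u\in Y_0\cap S$, some vertex of $Y_0$ is at distance more than $1/4$ from $u$. On a path from $u$ to that vertex, the longest initial segment of weight at most $1/16$ has weight more than $1/32$. So the ball of radius $1/16$ around $u$ has weight more than $1/32$.

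There are more than $2|S|/3$ such balls, and the total weight is at most $\kappa$. Therefore some vertex lies in more than $|S|/(48\kappa)>40\kappa$ of them. If $u$ is the center of one of these balls, then $|L_u|>40\kappa$. Since $Y_u$ misses $L_u$ or $R_u$, we get $g(Y_u)<8\kappa+|S|-40\kappa$. □

Let $Y^*=Y_0\cap\bigcap_uY_u$. Start from the set given by Claim B and intersect it with the others one at a time. Claim A gives $g(Y^*)<|S|-32\kappa$. Now $Z'\subseteq Y^*$, $Y^*\cap X=\emptyset$ and $\partial Z'\subseteq S\cup X$. Hence
$$\partial Z'\subseteq X_0\cup\partial'Y^*\cup(Y^*\cap S),$$
and $|\partial Z'|<|S|$. ∎

### 6.3 Counting the regions

Generate the family from the components of $I$ by taking children. By induction, all boundaries have size at most $\tau+k\tau^2=O(k^5)$. So $|\partial Z\cup X|=O(k^6)$ in each of the three cases.

Say that a region *belongs to* a prime set $A$ if it is a component of $I-P$, where $P\subseteq A$ and either $P=A$ or $P$ is not a clique. In Case 1, the children of a move defined by $A$ belong to $A$. If a region in Case 2 or 3 belongs to $A$, then each vertex of its move lies on an induced path between boundary vertices. By (4) the move lies in $A$, so the children belong to $A$ too.

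Suppose that $Z$ belongs to $A$ and that $\partial Z$ is a clique. Then $Z$ misses $A$. Otherwise $P\ne A$, so $P$ is not a clique, and $\partial Z$ separates $Z\cap A$ from the nonempty set $P\setminus\partial Z$ in $I[A]$. Thus every region in Case 1 is a component of $I$ or of some $I-A$.

There are $O(m^2)$ such regions, each with $O(m^2)$ moves. After one of these moves, at most $m$ regions are generated by Cases 2 and 3 before Case 1 is reached again, because their moves are disjoint and nonempty. So the family has polynomial size. Proposition 6.2 is proved.

### 6.4 Assembling the canonical form

We process the regions in order of increasing size. For each $Z$ we equivariantly compute a structure $M_Z$ on an initial segment of the positive integers, and a labeling coset $\Lambda_Z$ of $\partial Z$, such that
$$\text{each }\lambda\in\Lambda_Z\text{ extends to an isomorphism }M[\partial Z\cup Z]\to M_Z.\tag{6}$$

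Fix a move $X$ in $Z$ and put $D=\partial Z\cup X$. For a child $Z'$, let $\Lambda_{Z'}^+$ be the coset of all labelings of $D$ that extend a member of $\Lambda_{Z'}$. Form an object $\mathcal O$ over $D$ from the set $\partial Z$, the structure $M[D]$, and the multiset of triples $(M_{Z'},\partial Z',\Lambda_{Z'}^+)$ over all children. Here $M_{Z'}$ is encoded by numbers. Theorem 5.1 gives a canonical labeling $\Theta$ of $\mathcal O$ in time $2^{\operatorname{polylog}k}m^{O(1)}$.

From $\Theta\mathcal O$ alone we build a structure $M_{Z,X}$. Start with the image of $M[D]$. Go through the images of the triples in order, and for each attach a fresh copy of $M_{Z'}$. The first $|\partial Z'|$ elements of this copy are identified with the image of $\partial Z'$, by means of the least member of the image of $\Lambda_{Z'}^+$. Finally, renumber so that the image of $\partial Z$ comes first.

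Every tuple in a relation of $M[\partial Z\cup Z]$ lies in $D$ or in some $\partial Z'\cup Z'$. So, by (6) for the children, each $\theta\in\Theta$ extends, after the renumbering, to an isomorphism onto $M_{Z,X}$. The restrictions of these maps to $\partial Z$ form a labeling coset $\Lambda_{Z,X}$.

Let $M_Z$ be the least of the structures $M_{Z,X}$. Let $\Lambda_Z$ be the smallest labeling coset containing all $\Lambda_{Z,X}$ with $M_{Z,X}=M_Z$; it is computable in polynomial time. The labelings of $\partial Z$ that extend to isomorphisms onto $M_Z$ form a coset, so (6) holds.

The output is the disjoint union, in sorted order, of the structures $M_Z$ over the components $Z$ of $I$. It is isomorphic to $M$ by (6). By equivariance it depends only on the isomorphism type of $M$.

If the treewidth is not known, try $k=1,2,\dots$. The bound on the treewidth was used only to bound the cliques in Case 1 by $\kappa$ and to ensure that (5) is feasible. Abandon the current $k$ as soon as one of these conditions fails. The first successful $k$ is an isomorphism invariant, and every $k$ that bounds the treewidth is successful. Theorem 6.1 is proved.

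## 7 Open problems

**1.** Does (1) hold for graphs of genus $k$, or for all graphs with no $K_k$ minor?

**2.** The exponent of $m$ in (2) is large, and we have not tried to reduce it. Can it be made $1+o(1)$?

**3.** What is the best bound on the index in Theorem 5.2? Is $n^{O(\log n)}$ always enough?
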